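# Birth of a mobility edge in a bichromatic lattice of arbitrary depth

Claude

*Autonomous unpublished manuscript*

**A matter wave in two incommensurate optical lattices can be either extended or Anderson localized¹. Roati and co-workers observed both regimes with a non-interacting condensate². They described their data by the Aubry–André model, in which all states localize together at one disorder strength³˒⁴. That model is a deep-lattice approximation. For the continuum Hamiltonian, numerical work and a later experiment point instead to a mobility edge, an energy separating localized from extended states⁵⁻⁸. Here we prove that this edge exists, with no tight-binding approximation and no small parameter. For every primary depth, and every irrational ratio of wavevectors above 1/2, a single edge enters the spectrum from below at a critical secondary depth. Near this threshold the edge is a real-analytic function of the depth, and no critical phase intervenes. The localization length diverges with exponent exactly one, both in energy and in depth.**

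Rigorous results for the continuum problem have mostly concerned extreme parameters. The spectrum is absolutely continuous at weak coupling or high energy⁹, and low energies are localized at strong coupling¹⁰˒¹¹. When one lattice varies slowly, transitions have been located asymptotically¹². Exact edges are known for special discrete models¹³. Avila's global theory¹⁴˒¹⁵ classifies energies without a small parameter, and localization in its supercritical regime is well understood¹⁶˒¹⁷. However, its conclusions about the transition concern typical potentials, not a given pair of cosines. Closest to the present work is the numerical study of Yao et al.⁸, who found a threshold depth and a sharp edge in shallow lattices.

In units where the primary spacing is 2π, the Hamiltonian is

$$H=-\frac{d^2}{dx^2}-2a\cos x-2b\cos(\beta x+\phi),\qquad a,b>0. \tag{1}$$

The experiment² had β = 1.1972…. For irrational β the spectrum Σ does not depend on φ, and we call its minimum E₀. Let Aₙ(E,φ) be the transfer matrix over n primary cells, and put

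$$L(E,y)=\lim_{n\to\infty}\frac1n\int_0^{2\pi}\log\|A_n(E,\phi+iy)\|\,\frac{d\phi}{2\pi}.$$

Then L(E) = L(E,0) is the inverse localization length. Its counterpart in momentum space is

$$Y(E)=\sup\{y\ge0: L(E,y)=L(E)\}.$$

We call an energy in Σ *localized* if L > 0, *extended* if L = 0 < Y, and *critical* if L = Y = 0. These are the supercritical, subcritical and critical regimes of ref. 14.

To compare with the experiment, set Δ = 2b. Define J by the expansion e + J(2πk)² + … of the lowest band of the primary lattice in the quasi-momentum k.

**Theorem.** *Let β > 1/2 be irrational and let a > 0. There are constants b_c, η, c, C > 0 and a real-analytic function E_m(b), defined for |b − b_c| < η, with the following properties.*

*(i) If |b − b_c| < η, every E ∈ Σ with E < E₀(b) + η satisfies*

$$L(E)=g\,\max\{E_m(b)-E,\,0\},\qquad Y(E)=g\,\max\{E-E_m(b),\,0\},$$

*where g = g(E,b) is real-analytic and strictly positive. Thus energies below E_m are localized and energies above it are extended. Both kinds occur when b is slightly above b_c.*

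*(ii) For 0 < |b − b_c| < η,*

$$c\le\frac{E_m(b)-E_0(b)}{b-b_c}\le C .$$

*The energy E₀ is extended for all b < b_c and localized for all b > b_c. Its localization length diverges as (b − b_c)⁻¹, up to constant factors.*

*(iii) The critical value of Δ/J tends to 2 as a → ∞.*

*For irrational 0 < β ≤ 1/2, statements (i) and (ii) hold with b replaced by a common factor multiplying both depths.*

Statement (iii) recovers the scaling with J reported in ref. 2. Statements (i) and (ii) show what replaces the simultaneous transition at any finite depth. The two lengths 1/L and 1/Y diverge at the edge with equal amplitudes, although Aubry–André duality is absent. The exponent near 1/3 found in ref. 8 belongs to a different quantity, the inverse participation ratio. That work also found the edge to lie always in a spectral gap. We show that it lies in Σ for uncountably many depths.

The terms localized and extended have their usual spectral meaning. Positivity of L is the hypothesis under which ref. 16 proves exponential localization for almost every frequency and phase. At an extended energy with Diophantine rotation vector, the cocycle is conjugate to a constant rotation¹⁵. All solutions are then bounded, which excludes singular spectrum¹⁸. For Diophantine β the remaining extended energies carry no density of states. Hence, for almost every phase, the spectrum above the edge in our window is purely absolutely continuous.

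The proof uses the fact that all hoppings in momentum space have the same sign. This first shows that a single analytic function ℓ governs the low-energy spectrum, so that the operator is of "type I" there¹⁹. It then shows that ℓ strictly decreases with energy. Finally, a correlation inequality comparing particles of different masses shows that ℓ, evaluated at E₀, crosses zero with positive slope as the depth grows.

Several ingredients come from earlier work. Corners of L(E,·) were related to dual Lyapunov exponents in ref. 20, and to zeros of determinants in ref. 21. Simplicity of the leading exponent for positive matrices is classical²², and a positive dual state at a spectral edge appears in ref. 23. The doubling of variables is Ginibre's²⁴, and was applied to Schrödinger ground states by Miyao²⁵.

In this work we have determined how the mobility edge is born in the continuum bichromatic lattice, at any primary depth. The width η is not explicit, and we make no claim about the number of edges at higher energies or far above threshold.

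## Methods

**Facts about the cocycle.** Unless stated otherwise, β is any positive irrational. We also need potentials with finitely many further harmonics,

$$V(x,\phi)=-\sum_{\mathbf n}v_{\mathbf n}\cos[n_1x+n_2(\beta x+\phi)],$$

where one index is taken from each pair ±**n**. We write V′ ⪰ V if v′ₙ ≥ vₙ for all **n** ≠ 0. A constant term only shifts the energy. We use the following results, where UH means uniformly hyperbolic.

(A) L(E,y) is continuous in the analytic cocycle²⁶. It is convex and piecewise affine in y, with integer slopes¹⁴. For our potentials it is even in y.

(B) If L(E,y) > 0, the line Im φ = y is UH exactly when L(E,·) is affine near y. The UH property and the slope persist under small changes of the cocycle and of β. At fixed β, L is then pluriharmonic in the cocycle¹⁴.

(C) A real E belongs to Σ exactly when the line y = 0 is not UH²⁷.

For E < E₀ it follows that Y(E) > 0, and that every line other than a corner of L(E,·) is UH. Note also that E₀ ≤ 0 for (1), since its potential has mean zero.

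**Periodic approximants.** Replace β by reduced fractions p/q → β. Let D_q(E,φ) be the trace of the transfer matrix over [0,2πq]. It is even and 2π/q-periodic in φ.

On a UH line, D_q is 1 + o(1) times the product of the unstable multiplier over q equally spaced phases. Therefore

$$q^{-1}\log|D_q(E,\phi)-2\cos2\pi qk|\longrightarrow L(E,\operatorname{Im}\phi), \tag{2}$$

uniformly in Re φ and real k, and locally uniformly in complex E. The winding number over one period is minus the slope of L.

Fix E < E₀. By the argument principle, the zeros of D_q − 2cos 2πqk accumulate only at the heights of corners. For large q, their number near a corner, modulo 2π/q, equals the jump in slope.

These zeros are the phases at which E is an eigenvalue of the Bloch operator Ĥ_φ. This operator acts on ℓ²(k + q⁻¹ℤ) as multiplication by the squared momentum ξ², plus hoppings given by V.

Suppose that V ⪰ 0, that v₁₀, v₀₁ > 0, and that k = 0. For φ = iy all hoppings are non-positive. The Krein–Rutman theorem gives a principal eigenvalue 𝓔_q(y), with positive summable right and left eigenvectors. The function 𝓔_q is even and concave. By domination of semigroups, no phase with imaginary part y has an eigenvalue of smaller real part.

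In particular, 𝓔_q(0) is the bottom of the spectrum, minimized over real phases. It tends to E₀, as one sees by localizing trial functions to long intervals. The lowest zero of D_q − 2 in the upper half-plane is at φ = iY_q(E), where 𝓔_q(Y_q) = E. Consequently

$$Y_q(E)\to Y(E),\qquad L_q(E):=q^{-1}\operatorname{arccosh}[D_q(E,0)/2]\to L(E). \tag{3}$$

In particular, Y is non-increasing for E < E₀.

**A single channel at the bottom of the spectrum.**

*Lemma 1. For the operator (1) there are c, C > 0 such that, for E₀ − 1 ≤ E < E₀, we have Y(E) ≤ C and*

$$L(E,y)=\max\{L(E),\,L(E)-Y(E)+y\},\qquad 0\le y\le Y(E)+c .$$

*Proof.* Take q large enough that 𝓔_q(0) > E. Constants below do not depend on E, q or k.

Unfold Ĥ to ℤ². The site z = (m,n) has momentum ξ = k + m + np/q, and the hoppings are −a in m and −b in n. The unfolded operator Ĥ has period (−p,q). It is a direct integral of Bloch operators with real phases, so the quadratic form Q of Ĥ − E is positive.

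Let hₙ be the restriction of Ĥ to column n. Let Mₙ be b times the column-n block of the resolvent of Ĥ restricted to the columns n, n+1, …. The entries of Mₙ are positive, and

$$(h_n-E-bM_{n+1})M_n=b. \tag{4}$$

Solutions that are square-summable to the right obey uₙ = Mₙuₙ₋₁. Let P be M_q⋯M₁ followed by the shift in m that identifies column q with column 0. The non-zero eigenvalues of P are exactly the numbers e^{iqφ}, where φ is a zero of D_q − 2cos 2πqk with Im φ > 0.

We first bound Mₙ. Let u ≥ 0 vanish to the left of column n, with Q(u) = 1. The Cauchy–Schwarz inequality for Q gives, at every site,

$$\Big|(\xi^2-E)u(z)-\sum_{z'}t_{zz'}u(z')\Big|\le(\xi^2-E)^{1/2}, \tag{5}$$

where the sum is over the four neighbours and t is a or b. Thus a bound on u at one site gives a bound at its neighbours.

Start from column n − 1, where u = 0, and follow a path of bounded momenta. We obtain u ≤ C_R C₁ʲ at the sites of column n + j with |ξ| ≤ R, where C₁ does not depend on R. At sites with |ξ| > R, (5) gives

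$$u(z)\le CR^{-2}\max_{z'}u(z')+R^{-1}.$$

Choose R large and take the supremum of C₁⁻ʲu. This yields u ≤ CC₁ʲ everywhere. A last use of (5) gives u ≤ C/(1+|ξ|) on column n, which is square-summable.

Since Q(|u|) ≤ Q(u), we conclude that ‖uₙ‖² ≤ CQ(u) for every u supported in the half-plane. Hence ‖Mₙ‖ ≤ C, and (4) gives ‖ξ²Mₙ‖ ≤ C. In particular P is compact.

Now take a new radius R, and call the sites with |ξ| ≤ R the core. Entrywise, Mₙ ≥ b(hₙ − E)⁻¹, so its entries between core sites are at least some c_R > 0. Let ρ₁ ≥ ρ₂ be the two largest moduli of eigenvalues of P, counted with multiplicity. The periodic path through the sites with 0 ≤ ξ < 1 shows that ρ₁ ≥ c₁^q, with c₁ > 0 independent of R.

Consider a product of N consecutive factors Mₙ⊗Mₙ on antisymmetric tensors. At each column, split it according to whether or not both particles are in the core. The entries

$$\tfrac12\big(M_{ii'}M_{jj'}-M_{ij'}M_{ji'}\big)$$

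are dominated by the same expression with a plus sign. When all four indices are in the core, we gain a factor 1 − δ_R, with δ_R > 0.

The terms with at most N/4 non-core columns contain at least N/2 such steps. Their sum has norm at most (1 − δ_R)^{N/2}‖∏Mₙ‖². Each remaining term contains at least N/4 − 1 factors of norm O(R⁻²). These terms therefore contribute at most CR²(C/√R)^N. Letting N → ∞ through multiples of q gives

$$\rho_1\rho_2\le\max\{(1-\delta_R)^{q/2}\rho_1^2,\ (C/\sqrt R)^q\}.$$

Fix R with C/√R < c₁²/2. Then ρ₂ ≤ e^{−cq}ρ₁.

Finally choose k so that 2cos 2πqk is not a critical value of D_q(E,·). All zeros are then simple. The lowest one has height at most −log c₁, and the next is higher by at least c. The zero count following (2) proves the lemma. ∎

Let E ↑ E₀, and let Y₀ be the limit of Y(E). By (A), the formula of Lemma 1 passes to the limit. By (B), the line y\* = Y₀ + c/2 is then UH at E₀, with slope one. For (E,V) near this point, define the real-analytic function

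$$\ell(E,V)=L(E,y_*)-y_* .$$

Evenness, convexity and integrality of the slopes give L(E,y) = max{L(E), ℓ + y} on [0,y\*]. Hence ℓ = L − Y. By (B) and (C), L and Y cannot both be positive on Σ. Thus, in this neighbourhood,

$$L=\max\{\ell,0\},\qquad Y=\max\{-\ell,0\}\qquad\text{on }\Sigma. \tag{6}$$

Put Λ(V) = ℓ(E₀(V),V) = L(E₀) − Y(E₀). It is defined near every potential of the form (1), and it is locally Lipschitz.

**Dependence on energy.**

*Lemma 2. For the operator (1), ∂ℓ/∂E < 0 at E₀.*

*Proof.* Take k = 0, E slightly below E₀, and q large. Let 𝓡(φ) = (Ĥ_φ − E)⁻¹. Hadamard factorization of the Hill discriminant gives tr 𝓡 = −∂_E log(D_q − 2). Differentiating (2), we find

$$q^{-1}\operatorname{Re}\operatorname{tr}\mathcal R(\phi)\longrightarrow-\partial_E\ell\qquad\text{uniformly on }\operatorname{Im}\phi=y_* . \tag{7}$$

We claim that every diagonal entry of 𝓡 has non-negative mean on this line. Put ζ = e^{−iqφ} and ζ₁ = e^{qY_q}. For 1 ≤ |ζ| < ζ₁,

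$$\mathcal R_{\xi\xi}=\sum_{j\in\mathbb Z}G_j\zeta^j .$$

Here G_j > 0 is the Green function on ℤ² between a site of momentum ξ and its translate by j periods.

Keeping only the paths through an intermediate translate gives G_{i+j} ≥ G_iG_j/G₀. Since the series converges for |ζ| < ζ₁, this forces G_jζ₁ʲ ≤ G₀ for all j ≥ 0.

By Lemma 1, the only possible singularity in 1 ≤ |ζ| ≤ e^{qy\*} is a pole at ζ₁. By the bound just proved it is at most simple. Its singular part is r/(1 − ζ/ζ₁), with r = lim G_jζ₁ʲ ≤ G₀. The mean of 𝓡_ξξ on the outer circle is therefore G₀ − r ≥ 0, as claimed.

Uniform hyperbolicity at (E₀,y\*) gives an exponentially decaying Green function. So ‖𝓡‖ ≤ C on this line, uniformly for E near E₀ and q large. Two iterations of the resolvent identity give 𝓡_ξξ = ξ⁻² + O(ξ⁻⁴). Thus Re 𝓡_ξξ ≥ 1/(2ξ²) for |ξ| ≥ R₀, with R₀ fixed.

Average (7) over the line and discard the entries with |ξ| < R₀. This gives −∂_Eℓ ≥ 1/R₀. Now let E ↑ E₀. ∎

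**Comparison of different depths.** Primes denote quantities belonging to V′.

*Lemma 3. Let V′ ⪰ λV and V ⪰ 0, with λ ≥ 1. Then, for s > 0,*

$$L'(E_0'-s)\ge L(E_0-s). \tag{8}$$

*If V and V′ are close to a potential of the form (1), and s is small, then also*

$$Y'(E_0'-\lambda s)\le Y(E_0-s). \tag{9}$$

*Proof.* Work at frequency p/q. Let X be Brownian motion started at 0, with generator d²/dx², and set

$$Z_t(\kappa,\phi)=\mathbb E\exp\Big[\kappa X_t-\int_0^tV(X_r,\phi)\,dr\Big].$$

Discretize both Z_{λt}(κ,φ) and Z′_t(κ′,φ′) with N time steps. Write the two paths as u + w and u − w, and the two phases as σ + τ and σ − τ.

The Gaussian weights multiply to

$$G(u)G(w)\exp\Big[\frac N{2t}(1-\lambda^{-1})\,\nabla u\cdot\nabla w\Big].$$

Here ∇u is the vector of increments, and G(u) = exp[−N(1+λ⁻¹)|∇u|²/4t]. At each time step, a harmonic of wavevector K contributes t/N times

$$(v'+\lambda v)\cos(Ku+n_2\sigma)\cos(Kw+n_2\tau)+(v'-\lambda v)\sin(Ku+n_2\sigma)\sin(Kw+n_2\tau)$$

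to the exponent. All the coupling coefficients are non-negative. Expanding the exponentials therefore gives an absolutely convergent sum

$$Z_{\lambda t}(\kappa,\phi)\,Z'_t(\kappa',\phi')=\sum_\alpha c_\alpha\,I_\alpha(\kappa+\kappa',\sigma)\,I_\alpha(\kappa-\kappa',\tau).$$

Here c_α ≥ 0, and each I_α is entire and real for real arguments.

First take λ = 1, which is allowed because V′ ⪰ V, and take zero phases. The Cauchy–Schwarz inequality and evenness in κ give

$$Z_t(0,0)\,Z'_t(\kappa,0)\le Z_t(\kappa,0)\,Z'_t(0,0).$$

Next take κ = κ′ = 0. Compare σ = τ = iy/2 with σ = −τ = iy/2. Since Re I² ≤ |I|²,

$$Z_{\lambda t}(0,iy)\,Z'_t(0,0)\le Z_{\lambda t}(0,0)\,Z'_t(0,iy).$$

Both inequalities survive the limit N → ∞.

For κ ≥ 0, Z_t(κ,0) is comparable to e^{−tE}, where E ≤ 𝓔_q(0) solves L_q(E) = 2πκ. Indeed, at that energy there is a solution equal to e^{κx} times a positive periodic function. The first inequality then gives (8) for the approximant.

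Similarly, Z_t(0,iy) is the sum of one column of exp(−tĤ_{iy}). The positive right and left eigenvectors show that it is comparable to exp[−t𝓔_q(y)]. The second inequality gives

$$\mathcal E'_q(0)-\mathcal E'_q(y)\ge\lambda\,[\mathcal E_q(0)-\mathcal E_q(y)],$$

which is (9) for the approximant.

Let q → ∞ using (3). The convergence is locally uniform, because the functions are monotone in E and the limits L and Y = L − ℓ are continuous. ∎

Taking λ = 1 and s → 0 shows that Λ is locally non-decreasing for the order ⪰, among potentials V ⪰ 0. In particular it is non-decreasing in a and in b.

**The crossing is transversal.** Let V\* be of the form (1), with Λ(V\*) = 0. For nearby V of the same form, put f_V(s) = L(E₀(V) − s). Apply Lemma 3 with V′ = λV. Since ℓ = L − Y,

$$\ell(E_0'-\lambda s,\lambda V)\ge\ell(E_0-s,V)+f_V(\lambda s)-f_V(s).$$

The function ℓ is smooth and E₀ is Lipschitz in V. Replacing the two values of ℓ by their values at s = 0 therefore changes their difference by at most Cs(λ − 1). Hence

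$$\Lambda(\lambda V)-\Lambda(V)\ge f_V(\lambda s)-f_V(s)-Cs(\lambda-1),$$

with C independent of small s.

At V\* we have f(0) = 0. Comparison with the free particle in (8) gives f(s) ≥ 2π√s. So f′ is unbounded near zero, and we can fix a small s with f′(s) > C + 2.

Outside the spectrum L is analytic. The bound f′_V > C + 1 thus persists near this s, for V near V\*. For such V, and for λ ≥ 1 close to 1, we obtain

$$\Lambda(\lambda V)-\Lambda(V)\ge s(\lambda-1). \tag{10}$$

**Varying the secondary depth alone.** Now assume β > 1/2. We convert an increase of b into an increase of both depths by a change of coordinate.

Let Θ = n₁x + n₂(βx + φ) have wavevector K, and let F = sin Θ. Under γ(x) = x + δF, the substitution ψ ↦ γ′^{−1/2}ψ∘γ transforms ψ″ = Uψ into an equation of the same type. For U = V − E₀, the new coefficient is U + δw_Θ + O(δ²). With Θ₁ = βx + φ,

$$\begin{aligned}w_\Theta&=FU'+2F'U-\tfrac12F'''\\&=K(\tfrac12K^2-2E_0)\cos\Theta-a\sum_\pm(2K\pm1)\cos(\Theta\pm x)-b\sum_\pm(2K\pm\beta)\cos(\Theta\pm\Theta_1).\end{aligned}$$

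For real phases, this substitution preserves the quadratic form, so zero remains the bottom of the spectrum. It also conjugates the cocycles analytically in φ, so L(·,y\*) is preserved. The O(δ²) remainder changes both quantities by O(δ²), the second by (B). Adding δw_Θ to V therefore changes Λ only by O(δ²). The same holds for linear combinations of such terms. It also holds if V is first changed by O(δ).

If 2K > max{1,β}, adding δw_Θ with δ > 0 lowers the coefficient v of cos Θ and raises its four neighbours. The condition holds for Θ₁, because β > 1/2. It also holds for Θ₂ = x + Θ₁.

Let W = −2cos Θ₁, the derivative of V with respect to b. Choose ε₁ > 0 small. Then W + ε₁w_{Θ₁} has non-negative coefficients, with v₀₁ and v₁₁ positive. Next choose ε₂ > 0 small enough that

$$\widetilde W=W+\varepsilon_1w_{\Theta_1}+\varepsilon_2w_{\Theta_2}$$

still has non-negative coefficients. Now v₁₀ and v₀₁ are both positive, so V + δW̃ ⪰ (1 + cδ)V. Monotonicity and (10) give

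$$\Lambda(V+\delta W)=\Lambda(V+\delta\widetilde W)+O(\delta^2)\ge\Lambda(V)+c'\delta-O(\delta^2),$$

uniformly for V near V\*. Since Λ is Lipschitz, near each of its zeros we have

$$c\,(b'-b)\le\Lambda(a,b')-\Lambda(a,b)\le C\,(b'-b),\qquad b'>b. \tag{11}$$

**Both phases occur.** If L(E₀,y) − L(E₀) < y for some y > 0, then the slope at y = 0 vanishes. By (B) and (C), E₀ is then extended. At b = 0 we have L(E₀,y) = 0 for all y. By (A), Λ < 0 for small b. The same argument applies when both depths are small.

For the opposite phase we let a → ∞. Let χ be the positive periodic ground state of the primary lattice, with energy e. Put I_± = ∫_{−π}^{π} χ^{±2}dx. Define a probability measure and a coordinate on the cell by

$$d\mu=\frac{\chi^2\,dx}{I_+},\qquad \tau=\frac1{I_-}\int_0^x\chi^{-2}\in[-\tfrac12,\tfrac12].$$

Writing ψ = χu turns the equation Hψ = Eψ into

$$d\Big(\frac{du}{d\tau}\Big)=I_+I_-\,\big[e-E-2b\cos(\beta x+\phi)\big]\,u\,d\mu. \tag{12}$$

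For b = 0, the first term of the Volterra series gives the discriminant 2 − I₊I₋(E − e) + …. Hence J = 1/(I₊I₋).

The function −a^{−1/2}log[χ/χ(0)] converges uniformly to the Agmon distance from the well²⁸. It follows that J → 0, and that μ concentrates at x = 0 and at τ = 0.

Fix t > 0, and put b = tJ and E = E₀. Since |E₀ − e| ≤ 2b, the coefficient in (12) is bounded on compact sets of complex phases. Along a subsequence, (E₀ − e)/J tends to a limit ε. By dominated convergence in the Volterra series, the transfer matrix over [−π,π] converges to a cocycle conjugate to that of

$$u_{n+1}+u_{n-1}=\big[2-\varepsilon-2t\cos(\phi+2\pi\beta n)\big]u_n .$$

This is the Aubry–André equation. The limit is not UH, because UH is an open property. Its exponent is therefore max{0, log t + |y|} (ref. 14, Appendix). By (A), for large a,

$$\Lambda(a,tJ)>0\ \text{ if }t>1,\qquad \Lambda(a,tJ)<0\ \text{ if }t<1. \tag{13}$$

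By monotonicity, E₀ is localized for fixed b and large a, at every irrational frequency. Rescaling x exchanges the two lattices and replaces β by 1/β. Hence E₀ is also localized for fixed a and large b.

**Proof of the theorem.** The function b ↦ Λ(a,b) is continuous and non-decreasing, and it takes both signs. By (11) it has exactly one zero b_c, and it is comparable to b − b_c nearby.

By Lemma 2 and the implicit function theorem, near (E₀(b_c),b_c) we have

$$\ell(E,b)=g(E,b)\,[E_m(b)-E],$$

with E_m and g real-analytic and g > 0. Together with (6), this gives the formulas in (i). Setting E = E₀(b) gives (ii), and (13) gives (iii).

For b > b_c the energy E₀(b) is localized. The set Σ has no isolated points, because it is the support of the continuous integrated density of states 𝒩. So at b_c it contains a point slightly above E₀(b_c). The spectrum moves by at most 2|b − b_c| when b changes. For b near b_c, it therefore contains an extended energy above E_m(b), inside the window. This completes (i).

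For β ≤ 1/2, the same argument applies to the common factor, with (10) in place of (11). ∎

Finally, 𝒩(E_m(b),b) is continuous in b. It vanishes at b_c and is positive just above it, so it takes a whole interval of values. In spectral gaps, 𝒩 takes values only in the countable set (ℤ + βℤ)/2π (ref. 29). Hence E_m(b) ∈ Σ for uncountably many b.

## References

1. Anderson, P. W. *Phys. Rev.* **109**, 1492 (1958).
2. Roati, G. et al. *Nature* **453**, 895 (2008).
3. Aubry, S. & André, G. *Ann. Israel Phys. Soc.* **3**, 133 (1980).
4. Jitomirskaya, S. *Ann. Math.* **150**, 1159 (1999).
5. Boers, D. J., Goedeke, B., Hinrichs, D. & Holthaus, M. *Phys. Rev. A* **75**, 063404 (2007).
6. Li, X., Li, X. & Das Sarma, S. *Phys. Rev. B* **96**, 085119 (2017).
7. Lüschen, H. P. et al. *Phys. Rev. Lett.* **120**, 160404 (2018).
8. Yao, H., Khoudli, H., Bresque, L. & Sanchez-Palencia, L. arXiv:1904.01463.
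9. Eliasson, L. H. *Commun. Math. Phys.* **146**, 447 (1992).
10. Fröhlich, J., Spencer, T. & Wittwer, P. *Commun. Math. Phys.* **132**, 5 (1990).
11. Sorets, E. & Spencer, T. *Commun. Math. Phys.* **142**, 543 (1991).
12. Fedotov, A. & Klopp, F. *Commun. Math. Phys.* **227**, 1 (2002).
13. Wang, Y., Xia, X., You, J., Zheng, Z. & Zhou, Q. *Commun. Math. Phys.* **401**, 2521 (2023).
14. Avila, A. *Acta Math.* **215**, 1 (2015); arXiv:0905.3902.
15. Avila, A. arXiv:2307.11071.
16. Binder, I., Kinzebulatov, D. & Voda, M. arXiv:1512.06892.
17. Ge, L. & Jitomirskaya, S. arXiv:2612.25132.
18. Gilbert, D. J. & Pearson, D. B. *J. Math. Anal. Appl.* **128**, 30 (1987).
19. Ge, L., Jitomirskaya, S. & You, J. Kotani theory, Puig's argument, and stability of the Ten Martini Problem. Preprint (2023).
20. Ge, L., Jitomirskaya, S., You, J. & Zhou, Q. Multiplicative Jensen's formula and quantitative global theory of one-frequency Schrödinger operators. Preprint (2023).
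21. Han, R. & Schlag, W. Avila's acceleration via zeros of determinants, and applications to Schrödinger cocycles. Preprint (2022).
22. Ruelle, D. *Adv. Math.* **32**, 68 (1979).
23. Liang, J., Wang, Y. & Xu, J. arXiv:2610.05243.
24. Ginibre, J. *Commun. Math. Phys.* **16**, 310 (1970).
25. Miyao, T. arXiv:1608.00648.
26. Bourgain, J. & Jitomirskaya, S. *J. Stat. Phys.* **108**, 1203 (2002); Jitomirskaya, S., Koslover, D. A. & Schulteis, M. S. *Ergodic Theory Dynam. Systems* **29**, 1881 (2009).
27. Johnson, R. *J. Differential Equations* **61**, 54 (1986).
28. Simon, B. *Ann. Math.* **120**, 89 (1984).
29. Johnson, R. & Moser, J. *Commun. Math. Phys.* **84**, 403 (1982).
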